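\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb}

\title{The Crepant Resolution Conjecture for Cyclic $T$-Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\orb}{\mathrm{orb}}
\newcommand{\age}{\operatorname{age}}
\newcommand{\dbl}[1]{\langle\!\langle #1\rangle\!\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{exa*}{Example}
\newtheorem*{rem*}{Remark}

\begin{document}

\begin{abstract}
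Let $\cX$ be a projective orbifold surface with singularities of type $\frac{1}{dn^2}(1,dnq-1)$. For $n=1$ these are the type $A$ singularities. For $n>1$ they have no crepant resolution, but they do have $\QQ$-Gorenstein smoothings. We prove that the Crepant Resolution Conjecture extends to all $n$, with a smoothing in place of the resolution. In every genus and every non-zero degree, the Gromov--Witten invariants of the smoothing are obtained from those of $\cX$ by analytic continuation to an explicit affine subspace. The case $n=1$ implies the theorem of Coates, Corti, Iritani and Tseng.
\end{abstract}

\maketitle

\section{Introduction}

The Crepant Resolution Conjecture of Ruan and Bryan--Graber \cite{BG} predicts that a Hard Lefschetz orbifold and its crepant resolution have the same Gromov--Witten potentials, up to analytic continuation and an affine-linear change of variables. Coates, Corti, Iritani and Tseng \cite{CCIT} proved this in genus zero for the type $A$ surface singularities.

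The crepant resolution of a type $A$ singularity is deformation equivalent to its smoothing. Read as a statement about smoothings, the theorem therefore makes sense for every cyclic quotient surface singularity with a $\QQ$-Gorenstein smoothing. These are the \emph{cyclic $T$-singularities} $\frac{1}{dn^2}(1,dnq-1)$, with $q$ prime to $n$ \cite{KSB}. If $n>1$ they are not Gorenstein, they fail the Hard Lefschetz condition, and their orbifold cohomology has rank $dn^2$ while the cohomology of the Milnor fibre has rank $d$.

In this paper we show that the theorem survives. We treat every cyclic $T$-singularity, on an arbitrary projective orbifold surface $\cX$, in every genus. The generating functions of $\cX$ continue analytically over the complement of an affine hyperplane arrangement, and those of a smoothing $Y$ are their limits at a stratum of the arrangement. The precise statement is Theorem~\ref{thm:main}. It recovers the big quantum product of $Y$ from that of $\cX$ (Corollary~\ref{cor:QC}), and for $n=1$ it implies the main theorem of \cite{CCIT} (Corollary~\ref{cor:A}).

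We describe the local geometry in Section~\ref{sec:local} and state the results in Section~\ref{sec:QC}. In Section~\ref{sec:deg} we show by degeneration that the singular point, or its Milnor fibre, affects the invariants only through finitely many genus-zero functions. In Section~\ref{sec:mirror} we compute these by mirror symmetry. The main difficulty comes from the twisted sectors of age less than one. Their mirror map is governed by the periods of a cyclic cover of $\PP^1$, which degenerates at the stratum in question. We control it by combining the Riemann bilinear relations with the Picard--Lefschetz formula.

Earlier extensions of \cite{CCIT} concern Gorenstein singularities or birational maps. Higher-genus versions for the local type $A$ orbifolds are due to Zhou \cite{Zhou}, Hu \cite{Hu:A} and Brini--Cavalieri--Ross \cite{BCR}. Local type $D$ was settled by Hu \cite{Hu:D} in genus zero and by Brini--Ma \cite{BM} in all genera. Li--Perroni \cite{LP} treat the cohomological conjecture in all $ADE$ types, and Coates--Iritani--Jiang \cite{CIJ} treat toric crepant transformations. The idea of obtaining the quantum cohomology of a smoothing as a limit goes back to work of Li--Ruan on conifold transitions \cite{LR}; see also \cite{IX,MS,LWW}. We borrow from \cite{LR} the use of degeneration and a dimension count, and from Maulik--Pandharipande \cite{MP} the triangular relation between absolute and relative invariants. Mutations of Laurent polynomials \cite{ACGK} were linked to deformations by Ilten \cite{Ilten}. Our stratum is the one suggested by the mirror conjectures of \cite{ACC} for quantum periods of del~Pezzo surfaces.

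\section{The Local Models}
\label{sec:local}

Fix positive integers $d$ and $n$ with $m:=dn\geq2$. The singularity $p$ of type $\frac{1}{dn^2}(1,dnq-1)$ is the quotient of $\{ab=c^m\}$ by $\mu_n$ acting with weights $(B,A,1)$, where $A$ and $B$ are positive, prime to $n$, and $A+B=m$. After a finite base change, any one-parameter $\QQ$-Gorenstein smoothing has the form
\begin{equation}\label{eq:smoothing}
\Big\{ab=\prod_{j=1}^d\big(c^n-r_j(\tau)\big)\Big\}\Big/\mu_n,\qquad r_j(0)=0,
\end{equation}
where the functions $r_j$ are distinct and, if $n>1$, non-zero. The Milnor fibre $M$ has $b_1=0$ and $b_2=d-1$, and its boundary is a lens space. For these facts see \cite[\S3]{KSB} and \cite[\S2]{HP}.

In the lattice $\ZZ^2$ set
\[
\rho_1=(-A,n),\qquad\rho_2=(B,n),\qquad\xi=(0,1),\qquad h(i,l)=l/n.
\]
Then $p$ is the toric singularity of the cone $\sigma=\langle\rho_1,\rho_2\rangle$. It has a twisted sector $1_v$ for each lattice point $v=\alpha_1\rho_1+\alpha_2\rho_2$ with $0<\alpha_1,\alpha_2<1$. This sector has age $h(v)$, and pairs with $1_{\rho_1+\rho_2-v}$ to give $1/(mn)$. The sectors of age one are $v_k=\rho_1+(k,0)$, $0<k<m$.

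Let $S$ be the set of twisted sectors of age at most one. Equivalently, $S$ is the set of interior lattice points of $\sigma$ with $h\leq1$. Write each $v\in S$ as
\[
v=\alpha\rho_i+k_v\xi,\qquad 0\leq\alpha<1,\quad k_v>0,\quad i=i(v)\in\{1,2\},
\]
taking $i=1$ if $\alpha=0$, and put $v^*=\rho_i-v=(1-\alpha)\rho_i+k_v(-\xi)$.

Let $\cX_0$ be the toric orbifold with rays $\rho_1,\rho_2,-\xi$ and corresponding divisors $D_1,D_2,D$. Its fixed points are $p$ and $p_i=D_i\cap D$. Consider also the surfaces
\[
Z(r)=\Big\{ab=\prod_{j=1}^d(c^n-r_jw)\Big\}\subset\PP(B,A,1,n).
\]
The surface $Z(0)$ is $\cX_0$ with the orbifold structure at $p$ forgotten. Every $Z(r)$ contains $D=\{w=0\}$, and adjunction gives
\begin{equation}\label{eq:adj}
-K_{Z(r)}-D\equiv D/n.
\end{equation}
Let $\CC^\times$ act on $(a,b)$ with weights $(-\lambda,\lambda)$. On $\cX_0$ this is the cocharacter $(1,0)$.

For general $r$ we write $Y_0=Z(r)$. This is an orbifold with $Y_0\setminus D\cong M$, and its fixed points are $p_1$, $p_2$ and $o_j=\{a=b=0,\ c^n=r_jw\}$. Put $\Gamma_j=\{b=0,\ c^n=r_jw\}$ and
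\[
\fh_d=\Big\{t\in\CC^d:\sum t_j=0\Big\},\qquad
\fh_d^{\reg}=\{t\in\fh_d:\text{the $e^{t_j}$ are distinct}\}.
\]
For $t\in\fh_d$ the equivariant class $\sum t_j\Gamma_j$ restricts to zero on $D$ and to $\lambda t_j$ at $o_j$. This identifies $\fh_d$ with $H^2(M;\CC)$, and localization gives $(t,t)=-\sum t_j^2$.

If $n=1$, simultaneous resolution deforms $Y_0$ to the crepant resolution of $\cX_0$ at $p$. The class $t$ becomes $\sum_j(t_1+\dots+t_j)E_j$, where $E_j$ is the exceptional curve of the ray $v_j$. In particular $t\cdot E_j=t_{j+1}-t_j$.

\section{Cohomology and Quantum Cohomology}
\label{sec:QC}

Let $\cX$ be an orbifold surface with isolated orbifold points and projective coarse moduli space $X$, and let $p\in\cX$ be a cyclic $T$-singularity. We consider two situations.
\begin{itemize}
\item[(a)] $Y$ is the general fibre of a projective $\QQ$-Gorenstein deformation of $X$ over a curve which smooths $p$ and is locally trivial elsewhere.
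\item[(b)] $n=1$ and $Y$ is the crepant resolution of $X$ at $p$. Here we allow a torus to act on $\cX$, and work equivariantly.
\end{itemize}
In both cases $Y$ keeps the orbifold structure at the other singular points. Everything below holds, with the same proof, when several cyclic $T$-singularities are smoothed or resolved at once. One takes a copy of the variables $u$, $\theta$, $t$ for each point.

Call a class in $H^\bullet_{\orb}(\cX)$ \emph{outer} if its restriction to every sector over $p$, including the untwisted one, is zero. Since the link of $p$ is a rational homology sphere, $H^\bullet_{\orb}(Y)$ is the direct sum of the multiples of $1$, the outer classes, and $H^2(M)=\fh_d$.

Let $u=\sum_{k=1}^{m-1}u_k1_{v_k}$. For $\beta\in H_2(X;\QQ)$ and a list $\Phi=(\phi_1\psi^{i_1},\phi_2\psi^{i_2},\dots)$ of insertions, set
\[
\dbl{\Phi}^{\cX}_{g,\beta}(u)=\sum_{N\geq0}\frac{1}{N!}\langle\Phi,\underbrace{u,\dots,u}_{N}\rangle^{\cX}_{g,\beta},
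\qquad
\dbl{\Phi}^{Y}_{g,\beta}(t)=\sum_{\beta'}\langle\Phi\rangle^Y_{g,\beta'}\,e^{t\cdot\beta'}.
\]
The second sum is over the classes $\beta'$ on $Y$ which specialize or push forward to $\beta$. With $\zeta=\exp(\pi\ii/m)$, the formula
\begin{equation}\label{eq:theta}
\theta_i=\frac{(m+1-2i)\pi\ii}{m}-\frac1m\sum_{k=1}^{m-1}\zeta^{(2i-1)k}u_k,\qquad1\leq i\leq m,
\end{equation}
identifies the space of classes $u$ with $\fh_m$. The origin $u=0$ corresponds to a point $\theta^0\in\fh_m^{\reg}$.

For $t\in\fh_d$, let $t^{[n]}\in\fh_m$ be obtained by repeating each entry $n$ times. Fix $\eta\in\fh_m$ with distinct entries. A \emph{spiral path to} $t\in\fh_d^{\reg}$ is a path in $\fh_m^{\reg}$ which starts at $\theta^0$ and whose final part is
\[
\theta=t^{[n]}+\epsilon\eta,\qquad\arg\epsilon=|\epsilon|^{-3},\qquad|\epsilon|\to0.
\]
Such a path deforms to a spiral path to any nearby $t$.

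\begin{thm}\label{thm:main}
Let $g\geq0$, let $\beta\neq0$, and let $\Phi$ be a list of descendants of outer classes.
\begin{enumerate}
\item The sum $\dbl{\Phi}^Y_{g,\beta}$ is finite. The series $\dbl{\Phi}^{\cX}_{g,\beta}$ converges near $u=0$, and as a function of $\theta$ it continues analytically along every path in $\fh_m^{\reg}$.
\item Along any spiral path to $t\in\fh_d^{\reg}$ we have, locally uniformly in $t$,
\[
\lim_{\theta\to t^{[n]}}\dbl{\Phi}^{\cX}_{g,\beta}=\dbl{\Phi}^Y_{g,\beta}(t).
\]
\item If $n=1$ then $\dbl{\Phi}^{\cX}_{g,\beta}$ is entire, and equals $\dbl{\Phi}^Y_{g,\beta}$ under the substitution $t=\theta$.
\end{enumerate}
\end{thm}

Let $L\colon H^\bullet_{\orb}(Y)\to H^\bullet_{\orb}(\cX)$ fix $1$ and the outer classes, and be given on $\fh_d$ by the linear part of the map $t\mapsto u$ defined by $\theta=t^{[n]}$.

\begin{cor}\label{cor:QC}
In case \textup{(a)} the map $L$ preserves the Poincar\'e pairings. For $s$ outer, the big quantum products satisfy
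\[
(\phi_1\star_{s+t}\phi_2,\phi_3)_Y=\lim_{\theta\to t^{[n]}}(L\phi_1\star_{s+u}L\phi_2,L\phi_3)_{\cX}
\]
for all $\phi_1,\phi_2,\phi_3\in H^\bullet_{\orb}(Y)$. The limit is taken along a spiral path, coefficient by coefficient in $s$ and in the Novikov variables of $X$.
\end{cor}

The next statement is \cite[Theorem~1]{CCIT}.

\begin{cor}\label{cor:A}
The map $L$ identifies the $(\CC^\times)^2$-equivariant pairings and big quantum products of the $A_{m-1}$ orbifold $[\CC^2/\mu_m]$ and its crepant resolution, after analytic continuation and the substitution
\[
t\cdot E_j=-\frac{2\pi\ii}{m}+\frac1m\sum_{k=1}^{m-1}\zeta^{2jk}(\zeta^{-k}-\zeta^k)u_k.
\]
\end{cor}

\begin{exa*}
For every Markov triple $(a,b,c)$, the orbifold $\PP(a^2,b^2,c^2)$ has a $\QQ$-Gorenstein smoothing to $\PP^2$ \cite{HP}. So the number of plane curves of any given degree and genus through general points is a limit of orbifold generating functions of $\PP(a^2,b^2,c^2)$. For $\PP(1,1,4)$ there is one parameter $u$, and the stratum is $u=\pi$.
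\end{exa*}

\section{Degeneration}
\label{sec:deg}

We use the degeneration formula of Abramovich--Fantechi \cite{AF}. Suppose that a projective family of orbifolds over a curve has smooth total space, and that its central fibre is a reduced normal crossing divisor whose dual complex is a tree. Then an invariant of the general fibre is a sum over connected graphs. Each vertex contributes a relative invariant of one component. Each edge carries an intersection multiplicity, a pair of dual orbifold cohomology classes of the double locus, and a non-zero numerical factor. The formula is stated in \cite{AF} for two pieces, to which we reduce by colouring the tree alternately. It is proved by identities of virtual cycles, which are equivariant when a torus acts.

\subsection{Caps}

Let $\cX^\circ$ be the weighted blow-up of $X$ at $p$ given by the ray $\xi$, with its canonical orbifold structure. Its exceptional divisor $E$ is isomorphic to $D$. Blowing up $\cX\times\CC$ at $(p,0)$ along the ray $(\xi,1)$ degenerates $\cX$ to $\cX^\circ\cup\cX_0$, with $E$ glued to $D$. We call $\cX_0$ the \emph{cap} of $\cX$. In case (b) we resolve this family along the locus swept out by $p$, and the cap of $Y$ is the crepant resolution of $\cX_0$ at $p$.

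In case (a), blow up the origin of \eqref{eq:smoothing} with weights $\frac1n(B,A,1,n)$ on $(a,b,c,\tau)$. With $\tilde r_j=r_j/\tau$, the result is
\[
\Big\{ab=\prod_j\big(c^n-w\,\tilde r_j(\tau)\big)\Big\}\subset\big[(\CC^4\setminus0)\times\CC\,/\,\CC^\times\big],\qquad\tau=ww',
\]
where $(a,b,c,w,w')$ have weights $(B,A,1,n,-n)$. This is smooth near $w=0$, and its central fibre is the transverse union $\cX^\circ\cup Z(\tilde r(0))$. On $w\neq0$ we see \eqref{eq:smoothing} with $\tilde r_j$ in place of $r_j$. Near each remaining singular point the family therefore has the form \eqref{eq:smoothing} again, with index $n$ or $1$, and we repeat the construction there. Each step lowers the orders of vanishing of the relevant $r_i-r_j$, and of the $r_j$ if the index exceeds one, so the process stops. Thus $Y$ degenerates to $\cX^\circ\cup\cK$, where the cap $\cK$ is a tree of surfaces depending only on a finite jet of \eqref{eq:smoothing}.

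The closures of the curves $\Gamma_j$ are divisors in the total space near $\cK$, and they all cut out the same divisor $\{b=c^n=0\}$ on $\cX^\circ$. Hence $t\in\fh_d$ extends to a class on the total space which vanishes on $\cX^\circ$. Outer classes extend by pull-back, and vanish on the caps.

\subsection{The Cap Potential}

Let $\cP$ be the finite-dimensional space of polynomials in variables $q_v$, $v\in S$, which are homogeneous of degree one for the grading $\deg q_v=h(v)$.

\begin{pro}\label{pro:cap}
There are $\cP$-valued functions $F_{\cX}(u)$ and $F_Y(t)$, depending only on the caps, with the following properties. The first is a formal power series and the second is a finite sum of exponentials. For each $(g,\beta,\Phi)$ as in Theorem~\ref{thm:main} there is a polynomial function $\Pi$ on $\cP$ such that
\[
\dbl{\Phi}^{\cX}_{g,\beta}(u)=\Pi\big(F_{\cX}(u)\big),\qquad
\dbl{\Phi}^{Y}_{g,\beta}(t)=\Pi\big(F_Y(t)\big).
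\]
\end{pro}

\begin{proof}
The possible sectors and multiplicities of an edge along $E=D$ correspond to the lattice points $v=\alpha\rho_i+k\xi$ with $0\leq\alpha<1$ and $k>0$. The multiplicity is $k$. If $\alpha>0$ the sector is a point, and $TD$ has age $\alpha$ on the side of $\cX^\circ$ and $1-\alpha$ on the side of the cap. Give such an edge the weight $h(v)=\alpha+k/n$. If $\alpha=0$ the sector is untwisted, and the class on the side of the cap is either the point class or $1$. Give the edge the weight $h(v)$ or $h(v)+1$ respectively.

A \emph{cap component} is a connected component of the part of a graph which lies over the cap. Consider one of genus $g'$, with interior insertions $1_{v'}$. By \eqref{eq:adj}, its virtual dimension minus the degree of its constraints is
\begin{equation}\label{eq:vdim}
g'-1+\sum_{\text{edges along }D}(\text{weight})+\sum_{v'}\big(1-h(v')\big).
\end{equation}
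This remains true when the cap is a tree, if we sum over the vertices. Indeed, blowing up a point of index $n'$ adds $-1/n'$ times the new double curve to the log anticanonical class on one side, and this cancels the term \eqref{eq:adj} on the other side. Also each internal edge contributes $2-1=1$, which accounts for the genus of the graph.

As $\beta\neq0$, every cap component has an edge along $D$. It carries no outer insertions, and $u$ has age one. All weights are positive, so the integer \eqref{eq:vdim} is non-negative. The component contributes zero, equivariantly as well, unless $g'=0$ and the weights sum to $1$. In that case its edges are labelled by elements of $S$, and its contribution is independent of any equivariant parameters.

Let $F_{\cX}$ and $F_Y$ be the generating functions of these contributions, with $q_v$ marking an edge of type $v$, and with insertions $u$ or weights $e^{t\cdot\beta'}$. In case (a), the ampleness of $D$ on each $Z(r)$ bounds the classes which occur in $F_Y$. In case (b) the cap deforms, relative to $D$, to $Y_0$, so $F_Y$ is the same as in an instance of (a). Finally, $\beta$ bounds the total multiplicity along $E$. The sum over the remaining data is thus a polynomial $\Pi$ which involves only the relative invariants of $\cX^\circ$.
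\end{proof}

It suffices, then, to compare $F_{\cX}$ with $F_Y$ in case (a). We can do this on a surface of our choice. From now on we take $\cX=\cX_0$, with the smoothing $Z(r(\tau))$. Here the $r_j$ are replaced by Taylor polynomials of high order, which does not change $\cK$. The general fibre is $Y_0$, and the outer classes are those pushed forward from $D$. We record the degree $\nu=D\cdot\beta$ by $Q^\nu$.

We will need two facts about a genus-zero vertex on $\cX_0^\circ$ of degree $\nu$ whose edges, at least one in number, are labelled by elements $v\in S$.
\begin{itemize}
\item[(V1)] We have $\nu\geq\sum k_v$, because $D-E\equiv n(D_1+D_2)$ is a sum of fibres of a ruling and so is nef.
\item[(V2)] If the vertex has no insertions then it contributes zero. Indeed $\nu$ is then a positive integer, and the virtual dimension $-1+\nu(1+\frac1n)+\sum(1-h(v))$ is positive.
\end{itemize}

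\section{Mirror Symmetry}
\label{sec:mirror}

\subsection{The $I$-Function}

Write $\bx^{(i,l)}=x^iy^l$. Consider a projective toric orbifold surface, with $\CC^\times$ acting through $(1,0)$, and a Laurent polynomial $W$ in which the monomial of each ray $\rho$ has coefficient $\gamma_\rho$. At the fixed point $o$ of a cone $\langle\rho,\rho'\rangle$, define $\lambda_\rho,\lambda_{\rho'}$ by $\lambda_\rho\rho+\lambda_{\rho'}\rho'=(\lambda,0)$. Put $W_o=\gamma_\rho\bx^\rho+\gamma_{\rho'}\bx^{\rho'}$ and
\[
\Lambda_o\big(\bx^{\alpha\rho+\alpha'\rho'}\big)=\gamma_\rho^{-\alpha}\gamma_{\rho'}^{-\alpha'}(\lambda_\rho)_\alpha(\lambda_{\rho'})_{\alpha'}\,1_{\langle\alpha\rangle\rho+\langle\alpha'\rangle\rho'}.
\]
Here $\langle\alpha\rangle$ is the fractional part, $(\lambda)_\alpha=1$ for $0\leq\alpha<1$, and $(\lambda)_{\alpha+1}=(\lambda-\alpha z)(\lambda)_\alpha$. The extended $I$-function $I(W)$ is a series in $z^{-1}$, with coefficients in non-localized equivariant orbifold cohomology, whose restrictions are
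\[
I(W)|_o=z\,\Lambda_o\big(e^{(W-W_o)/z}\big).
\]

Suppose that each further monomial $\bx^{\alpha\rho+\alpha'\rho'}$ of $W$, written in the cone which contains it, has coefficient $\gamma_\rho^\alpha\gamma_{\rho'}^{\alpha'}$ times a formal series without constant term. The mirror theorem \cite{CCIT:mirror} says that $I(W)$ then lies on Givental's cone:
\begin{equation}\label{eq:cone}
I(W)=z+\bt(-z)+\sum_{\beta,N,i}\frac{\prod_\rho\gamma_\rho^{D_\rho\cdot\beta}}{N!}
\Big\langle\frac{\phi_i}{z-\psi},\underbrace{\bt(\psi),\dots,\bt(\psi)}_{N}\Big\rangle_{0,\beta}\phi^i.
\end{equation}
Here $\bt$ involves only non-negative powers of $z$, and $\{\phi_i\}$, $\{\phi^i\}$ are dual bases. Let $t_0$ be the $H^0$-component of the coefficient of $z^0$ in $I(W)$. It can be read off at any fixed point. By the String Equation, $\bar I(W)=e^{-t_0/z}I(W)$ also lies on the cone.

Let $h_o$ be the linear function equal to $1$ on $\rho$ and $\rho'$. A product of monomials $\bx^v$ from $W-W_o$ contributes to $I(W)|_o$ a term
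\begin{equation}\label{eq:order}
O\big(z^{\,1-\sum(1-h_o(v))-\age}\big),
\end{equation}
where $\age$ is the age of the resulting sector. The coefficient of the power of $z$ displayed is independent of $\lambda$.

Set
\[
f_\theta(x)=x^{-A}\prod_{i=1}^m(1+e^{\theta_i}x),\qquad
G(x)=\prod_{j=1}^d(1+e^{t_j}x)=\sum_{j=0}^dG_jx^j.
\]
Note that $f_{\theta^0}y^n=\bx^{\rho_1}+\bx^{\rho_2}$. We use the two type $A$ mirror maps, as given in the proof of \cite[Proposition~4]{CCIT}.
\begin{itemize}
\item[(M1)] The monomials of $f_\theta y^n$ alone contribute $z+u+O(z^{-1})$ at $p$, where $u$ and $\theta$ are related by \eqref{eq:theta}. This series does not depend on $n$, since $v_k=(1-\frac km)\rho_1+\frac km\rho_2$.
\item[(M2)] Take the rays $(j,-1)$, $0\leq j\leq d$, with divisors $E_j$. The monomials of $G/y$ alone contribute $z+\mu+O(z^{-1})$, where for $\Re t_1\gg\dots\gg\Re t_d$
\[
\mu+\sum_{0<j<d}(\log G_j)E_j=\sum_{0<j<d}(t_1+\dots+t_j)E_j.
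\]
\end{itemize}

For $v\in S$ define integers $j_v$ and $l_v$ by $v^*=(j_v,l_v)$ if $i(v)=1$, and by $v^*=(j_v+dl_v,l_v)$ if $i(v)=2$. Then $0\leq l_v<n$. With formal variables $s_v$, let
\begin{align*}
W_Y&=x^{-A}y^n+\sum_{v\in S}s_vQ^{k_v}x^{j_v}y^{l_v}+QG/y,\\
W_{\cX}&=f_\theta y^n+\sum_{v\in S}s_vQ^{k_v}x^{j_v}G^{l_v}y^{l_v}+\sum_{0<l<n}P_l(x)y^l+Q/y.
\end{align*}
Here $P_ly^l$ is a combination of the $dl$ monomials $\bx^{(i,l)}$ interior to $\sigma$. Its coefficients, to be chosen later, are polynomials in the $s_vQ^{k_v}$ without constant term.

The exponents in $x^{j_v}G^{l_v}y^{l_v}$ are $v^*$ and points lying between $v^*$ and the far edge of $\sigma$. For the latter, the coefficient of $-\xi$ is less than $k_v$. So the mirror theorem for $\cX_0$ applies to $W_{\cX}$, formally near $\theta^0$. Put
\[
R(\theta,t,P)=\big(\bar I(W_{\cX})|_{p_1},\ \bar I(W_{\cX})|_{p_2}\big).
\]
Under $\Lambda_{p_i}$, every term of $W_{\cX}-W_{p_i}$ acquires a positive total power of $Q$, except for the terms $s_vQ^{k_v}\bx^{v^*}$ with $i(v)=i$, which acquire $Q^0$. Hence $R$ is a power series in $s$ and $Q^{1/AB}$ whose coefficients are \emph{polynomials} in the coefficients of $f_\theta$, $G$ and $P$. Moreover $R|_{Q=0}$ does not depend on $(\theta,t,P)$.

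\subsection{From $I$-Functions to Caps}

Any $F\in\cP$ defines genus-zero correlators of outer classes, by means of the polynomials $\Pi$. In degree zero we use the invariants of $\cX_0$, which are computed near $D$. When $\bt$ is outer, the restriction of the right-hand side of \eqref{eq:cone} to $p_1$ and $p_2$ involves only such correlators. We say that $F$ \emph{realizes} $R=R(\theta,t,P)$ if $R$ is this restriction for some outer $\bt$.

\begin{pro}\label{pro:rec}
There is a polynomial map $\Psi$, involving finitely many coefficients of $R$, such that $F=\Psi(R)$ whenever $F$ realizes $R$.
\end{pro}

\begin{proof}
An outer class is determined by its restrictions to $p_1$ and $p_2$, and pairing with it is computed by localization at these points. So $R$ determines linearly both $\bt$ and the series
\begin{equation}\label{eq:onept}
\sum_{\nu,N}\frac{Q^\nu}{N!}\langle\phi\psi^j,\bt,\dots,\bt\rangle_{0,\nu},\qquad\phi\text{ outer}.
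\end{equation}
Now set $\lambda=0$. The value $\bt_0(s)=\sum s_v\chi_v+O(s^2)$ of $\bt$ at $Q=0$ is the same for all $R$. Let $\pi_v(\bt)$ be the total contribution of a genus-zero vertex on $\cX_0^\circ$ with degree $k_v$, a single edge $v$, and insertions $\bt$. We include the factor attached to the edge. By (V2), $\pi_v(0)=0$.

\emph{We claim that the series $\pi_v(\bt_0(s))$, $v\in S$, are formal co-ordinates in $s$.} Apply the mirror theorem to $f_{\theta^0}y^n+s_vQ^{k_v}\bx^{v^*}+Q/y$, and take the part linear in $s_v$. At $p$, the term with no factor $Q/y$ is a non-zero multiple of
\[
Q^{k_v}1_{\rho_1+\rho_2-v}\big(z^{-1}+O(z^{-2})\big).
\]
By \eqref{eq:order}, every other term has order less than $-\age$ in $z$. Therefore the input is an outer class $\tilde\chi_v=\chi_v+(\text{positive powers of }Q)$, and for $v'\in S$
\begin{equation}\label{eq:diag}
\sum_\nu Q^\nu\langle\tilde\chi_v,1_{v'}\rangle^{\cX_0}_{0,\nu}=
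\begin{cases}C_vQ^{k_v},\ C_v\neq0,&v'=v,\\0,&v'\neq v.\end{cases}
\end{equation}

We compute the same invariants by degeneration. By \eqref{eq:vdim} all edges are labelled by elements of $S$. By (V2) there is only one vertex on $\cX_0^\circ$, so each cap component has a single edge, say $v''=\alpha\rho_i+k\xi$. Its degrees $\nu_1,\nu_2$ on $D_1,D_2$ satisfy $\nu_1\rho_1+\nu_2\rho_2=k\xi$. The degree of a line bundle is congruent modulo $\ZZ$ to the sum of its ages at the markings. So modulo $\ZZ\rho_1+\ZZ\rho_2$ we have $v''\equiv v'$ if the component carries $1_{v'}$, and $v''\equiv0$ otherwise. The latter is impossible, so the graph has exactly one edge, labelled $v'$. It follows that $\langle\,\cdot\,,1_{v'}\rangle_{0,\nu}$ vanishes on outer insertions for $\nu<k_{v'}$, and for $\nu=k_{v'}$ it is a constant multiple of the linear part of $\pi_{v'}$. Comparing with \eqref{eq:diag} shows that $\partial\pi_{v'}/\partial s_v$ is an invertible diagonal matrix at $s=0$. This proves the claim.

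Let $F_k$ be the part of $F$ made up of the monomials $\prod q_v$ with $\sum k_v=k$. By (V1), a cap component of total multiplicity at least $k$ contributes to the coefficient of $Q^k$ in \eqref{eq:onept} only if its multiplicity is exactly $k$, it is the only cap component, and each adjacent vertex has minimal degree. So that coefficient equals
\begin{equation}\label{eq:lead}
\partial_{\phi\psi^j}\,F_k\big(\pi(\bt)\big)\big|_{\bt=\bt_0(s)}
\end{equation}
plus a universal polynomial expression in the coefficients of $\bt$ and of the $F_{k'}$ with $k'<k$. If \eqref{eq:lead} vanishes for all $\phi$ and $j$, then $F_k(\pi(\bt_0(s)))$ is constant, and the claim gives $F_k=0$. Thus \eqref{eq:lead} is a fixed injective linear function of $F_k$. Finitely many of its coefficients determine $F_k$, and we construct $\Psi$ by induction on $k$.
\end{proof}

\subsection{The Smoothing}

\begin{pro}\label{pro:Y}
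$F_Y(t)$ realizes $R(t^{[n]},t,0)$.
\end{pro}

\begin{proof}
Write $Y_0$ as $\{ab=\prod_j(w-c^n/r_j)\}$ and let the $r_j$ tend to infinity. The limit $\{ab=w^d\}$ is toric, with an $A_{d-1}$ singularity at $a=b=w=0$. By simultaneous resolution, $Y_0$ deforms $\CC^\times$-equivariantly to the toric orbifold $Y'$ with rays
\[
\rho_1,\ (0,-1),\ (1,-1),\ \dots,\ (d,-1).
\]
The point $o_j$ corresponds to $\langle(j-1,-1),(j,-1)\rangle$. The cone of $p_1$ is the same as in $\cX_0$, and the cone of $p_2$ is the image of that in $\cX_0$ under the shear $(i,l)\mapsto(i-dl,l)$. Restricting to fixed points shows that $D$ becomes $\sum_{j=0}^dE_j$ and that $t$ becomes $\sum_{0<j<d}(t_1+\dots+t_j)E_j$.

Apply the mirror theorem for $Y'$ to $W_Y$. At $o_j$ we have $h_{o_j}(i,l)=-l$, which is non-positive on every monomial outside $QG/y$. By \eqref{eq:order} and (M2), $\bar I(W_Y)|_{o_j}=z+\mu+O(z^{-1})$. The Divisor Equation and (M2) show that $e^{-\mu/z}\bar I(W_Y)$ has the form \eqref{eq:cone} with $\bt$ outer and with weights $Q^{D\cdot\beta}e^{t\cdot\beta}$. The class $\mu$ vanishes at $p_1$ and $p_2$.

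It remains to see that $I(W_Y)|_{p_i}=I(W_{\cX})|_{p_i}$ when $\theta=t^{[n]}$ and $P=0$. In this case $f_\theta=x^{-A}G^n$, so
\[
W_Y(x,y)=W_{\cX}\big(x,y/G(x)\big).
\]
The functional $Ue^{W_o/z}\mapsto\Lambda_o(U)$ annihilates the image of $y\partial_y$. This follows from the recursion for $(\lambda)_\alpha$, because the second co-ordinate of $\lambda_\rho\rho+\lambda_{\rho'}\rho'$ is zero. At $p_1$ the variable $x$ has positive order in $Q$. So the substitution $y\mapsto y/G$ is the $Q$-adically convergent operator $\exp(-\log G\cdot y\partial_y)$, which changes $e^{W_{\cX}/z}$ by an element of that image. At $p_2$ the variable $x^{-1}$ has positive order. There the substitution is the shear composed with $y\mapsto y/(x^{-d}G)$, and the same argument applies.

This proves the proposition in the region of (M2). Each coefficient of the resulting identity is a finite sum of exponentials in $t$, so it holds for all $t$.
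\end{proof}

\subsection{The Orbifold}

For $\theta\in\fh_m^{\reg}$, let $C_\theta$ be the smooth projective model of the curve $f_\theta(x)y^n=1$. It is a $\mu_n$-cover of the $x$-line, totally ramified over $0$, $\infty$ and the $m$ roots of $f_\theta$, and has genus $m(n-1)/2$. If $h(v)\notin\ZZ$ then $\bx^v\,dx/x$ has no residues, since its poles are fixed by $\mu_n$. We write $[\bx^v]\in H^1(C_\theta;\CC)$ for its class. The forms with $v\in S$ and $h(v)<1$ are holomorphic, and by counting they are a basis of $H^{1,0}(C_\theta)$.

Over the universal cover of $\fh_m^{\reg}$, let $H^-\subset H^1(C_\theta)$ be the parallel transport of $H^{0,1}(C_{\theta^0})$. The flat Hermitian form $\ii\int\omega\wedge\bar\omega$ is negative definite on $H^-$ and positive definite on $H^{1,0}(C_\theta)$. Hence there is everywhere a $\mu_n$-invariant decomposition
\begin{equation}\label{eq:opp}
H^1(C_\theta)=H^{1,0}(C_\theta)\oplus H^-.
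\end{equation}

Write $W_{\cX}=f_\theta y^n+\sum_{0\leq l<n}V_l(x)y^l+Q/y$. For $0<l<n$ set
\begin{equation}\label{eq:omega}
\omega_l=\sum_{N\geq1}\frac{(-1)^{N-1}\Gamma(N-1+\frac ln)}{N!}
\sum_{\substack{0<l_1,\dots,l_N<n\\\sum(n-l_i)=n-l}}\big[V_{l_1}\cdots V_{l_N}\,y^{l_1+\dots+l_N}\big].
\end{equation}
This is $\Gamma(l/n)[V_ly^l]$ plus terms which involve only the $V_{l'}$ with $l'>l$. By \eqref{eq:opp} and descending induction on $l$, there is a unique $P=P(\theta,t)$ such that all the $\omega_l$ lie in $H^-$. Its coefficients are holomorphic in $t$, and in $\theta$ on the universal cover.

\begin{pro}\label{pro:X}
As formal series at $u=0$, $F_{\cX}(u)$ realizes $R(\theta,t,P(\theta,t))$ for every $t$.
\end{pro}

\begin{proof}
By the mirror theorem it is enough to show that $\bar I(W_{\cX})|_p=z+u+O(z^{-1})$. By \eqref{eq:order} and (M1), the only further terms which can occur have order $z^0$ and lie in sectors of age $l/n$ with $0<l<n$. They come from the products of the $V_{l_i}$ listed in \eqref{eq:omega}, multiplied by monomials of $f_\theta y^n$. We may compute them at $\lambda=0$.

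For $h(v)\notin\ZZ$, put $e_\theta(v)=(-z)^{\lfloor h(v)\rfloor}\Gamma(h(v))[\bx^v]\in H^1(C_\theta)[z^{\pm1}]$. Let $v=\alpha_1\rho_1+\alpha_2\rho_2$. On $C_{\theta^0}=\{\bx^{\rho_1}+\bx^{\rho_2}=1\}$, the exactness of $d\bx^v$ gives $h(v)[\bx^{v+\rho_i}]=\alpha_i[\bx^v]$. That is,
\[
e_{\theta^0}(v+\rho_i)=-\alpha_iz\,e_{\theta^0}(v).
\]
This is the recursion which defines $\Lambda_p$, and no $\alpha_i$ is an integer. So the linear map $\iota(1_v)=e_{\theta^0}(v)$ satisfies $\iota\Lambda_p(\bx^v)=e_{\theta^0}(v)$ for all such $v$. Furthermore, $z$ times the Gauss--Manin derivative of $e_\theta(v)$ in the coefficient of $\bx^{v_k}$ is $e_\theta(v+v_k)$. Taylor's formula now gives
\[
\iota\Lambda_p\big(\bx^v\,e^{(f_\theta-f_{\theta^0})y^n/z}\big)=e_\theta(v).
\]
Thus $\iota$ sends the total contribution of the products in \eqref{eq:omega} to $\omega_l$.

The map $\iota$ takes the span of the twisted sectors of age less than one isomorphically to $H^{1,0}(C_{\theta^0})$. It takes the sectors of age greater than one into $H^{0,1}(C_{\theta^0})$. Indeed, the group dual to $\ZZ^2/(\ZZ\rho_1+\ZZ\rho_2)$ acts on $C_{\theta^0}$, and the characters of those sectors do not occur in $H^{1,0}$. So $\omega_l\in H^-$ says exactly that the terms of age $l/n$ vanish.
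\end{proof}

\subsection{Analytic Continuation}

\begin{pro}\label{pro:limit}
Along a spiral path to $t\in\fh_d^{\reg}$, the coefficients of $P(\theta,t)$ are $O(|\epsilon|)$, locally uniformly in $t$.
\end{pro}

\begin{proof}
Let $t$ vary in a small closed ball. Fix a compact annulus $\mathcal A\subset\CC^\times$ centred at $0$ whose interior contains the roots $\kappa_j=-e^{-t_j}$ of $G$. For a Laurent polynomial $U(x)$ set
\[
\|U\|_l=\sup_{x\in\mathcal A}\frac{|U(x)|}{(|\epsilon|+|G(x)|)^l}.
\]
Then $\|UU'\|_{l+l'}\leq\|U\|_l\|U'\|_{l'}$, and $\|x^jG^l\|_l$ is bounded.

Suppose that $0<l<n$, that $U_0y^l\,dx/x$ is holomorphic, and that $\|U_0\|_l$ is bounded. Cauchy's estimates give $U_0^{(i)}(\kappa_j)=O(|\epsilon|^{l-i})$ for $i<l$. Since $U_0$ involves only $dl$ consecutive monomials, Hermite interpolation gives $U_0=O(|\epsilon|)$. By \eqref{eq:omega} and descending induction on $l$, it therefore suffices to prove the following estimate.

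\medskip
\emph{Fix a positive integer $l'\equiv l\pmod n$ and a finite-dimensional space of Laurent polynomials $U$. If $U_0y^l\,dx/x$ is holomorphic and $[Uy^{l'}+U_0y^l]\in H^-$, then $\|U_0\|_l\leq C\|U\|_{l'}$ for small $|\epsilon|$ on the spiral.}
\medskip

Suppose not. Then there is a sequence with $\epsilon\to0$, $t$ convergent, $\|U_0\|_l=1$ and $\|U\|_{l'}\to0$. Put
\[
\omega=\epsilon^{-1}(Uy^{l'}+U_0y^l)\,dx/x.
\]
We will show that $\omega$ eventually has positive Hermitian norm, which contradicts $[\omega]\in H^-$.

\emph{The limit of the curve.} Near $\kappa_j$ use the co-ordinates $x=\kappa_je^{-\epsilon\tilde x}$, $y=\tilde y/\epsilon$. In them $C_\theta$ converges to a curve
\[
\Sigma_j:\qquad\tilde y^{\,n}\prod_{i=(j-1)n+1}^{jn}(\tilde x-\eta_i)=\text{non-zero constant},
\]
whose smooth completion $\overline\Sigma_j$ has $n$ points at infinity. After passing to a subsequence, $\epsilon^{-l}U_0$ converges to a polynomial $b_j(\tilde x)$ of degree less than $l$. The $b_j$ are not all zero. Otherwise Taylor's formula at the $\kappa_j$, together with $U_0=O(|\epsilon|)$, would give $\|U_0\|_l\to0$. Since $\|U\|_{l'}\to0$, the form $\omega$ converges to $-b_j\tilde y^{\,l}d\tilde x$ away from the branch points. This limit is holomorphic on $\overline\Sigma_j$, apart from at most simple poles at infinity.

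The preimage of a small fixed circle around $\kappa_j$ consists of $n$ loops, which we call \emph{necks}. Cutting $C_\theta$ along the necks leaves the pieces modelled on the $\Sigma_j$ and one piece of genus zero. Over the sector $0\leq\arg\epsilon\leq2\pi$, choose a flat symplectic basis of $H_1(C_\theta)$ consisting of
\begin{itemize}
\item[(i)] symplectic bases for the $\overline\Sigma_j$, represented by loops fixed in the co-ordinate $\tilde x$;
\item[(ii)] $n-1$ of the necks at each $\kappa_j$;
\item[(iii)] cycles dual to those in (ii).
\end{itemize}
Let $|\omega|$ be the largest absolute value of a period in this basis. The cycles can be represented by loops over $\mathcal A$ of bounded length in $x$, at distance at least a fixed multiple of $|\epsilon|$ from the roots of $f_\theta$. On such loops $|y|\leq C/(|\epsilon|+|G|)$. Hence
\[
|\omega|=O(|\epsilon|^{-1}).
\]

\emph{The neck periods.} When $\epsilon$ goes once around zero, each cluster of $n$ roots makes a full turn. The monodromy $T$ is therefore the product of the Dehn twists about the necks $\delta$. By the Picard--Lefschetz formula,
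\[
T^J=1+J(T-1),\qquad\int(T-1)\omega\wedge\bar\omega=\pm\sum_\delta\Big|\int_\delta\omega\Big|^2.
\]
In particular the neck periods vanish on $\ker(T-1)$, so $|\int_\delta\omega|\leq C|(T-1)\omega|$.

The spiral has made about $|\epsilon|^{-3}/2\pi$ turns. So for an integer $J$ of this size, $T^J\omega$ lies in a negative definite subspace which is fixed in our basis. Since $T$ preserves the Hermitian form,
\[
|T^J\omega|^2\leq C\Big|\int\omega\wedge\bar\omega\Big|\leq C'|\omega|^2.
\]
It follows that $|J|\,|(T-1)\omega|\leq C''|\omega|$, and so every neck period is $O(|\epsilon|^2)$.

\emph{The contradiction.} The limits of the neck periods are, up to a constant, the residues of $b_j\tilde y^{\,l}d\tilde x$ at infinity. These forms are thus holomorphic on $\overline\Sigma_j$. Now compute the Hermitian norm of $[\omega]$ by the bilinear relations. The cycles (ii) and (iii) contribute $O(|\epsilon|^2\cdot|\epsilon|^{-1})$. The contribution of the cycles (i) tends to the sum of the norms of the holomorphic forms $b_j\tilde y^{\,l}d\tilde x$, which is positive.
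\end{proof}

\subsection{The Proof of Theorem~\ref{thm:main}}

Propositions~\ref{pro:rec}, \ref{pro:Y} and \ref{pro:X} give
\[
F_{\cX}(u)=\Psi\big(R(\theta,t,P(\theta,t))\big),\qquad
F_Y(t)=\Psi\big(R(t^{[n]},t,0)\big).
\]
The composite $\Psi\circ R$ is polynomial in the coefficients of $f_\theta$, $G$ and $P$. So $F_{\cX}$ converges near $u=0$, and extends holomorphically to the universal cover of $\fh_m^{\reg}$. By Proposition~\ref{pro:limit} it tends to $F_Y(t)$ along any spiral path to $t$, locally uniformly in $t$. If $n=1$ there is no $P$, so $F_{\cX}$ is entire and equals $F_Y$ at $t=\theta$. Proposition~\ref{pro:cap} transfers these statements to every generating function of every $\cX$ and $Y$. \hfill$\Box$

\begin{proof}[Proof of Corollary~\ref{cor:QC}]
If $\theta'$ is the linear part of \eqref{eq:theta}, then
\[
\sum_i(\theta'_i)^2=-\frac1m\sum_ku_ku_{m-k}=-n\,(u,u)_{\cX}.
\]
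Taking $\theta'=t^{[n]}$ gives $(Lt,Lt)_{\cX}=-\sum t_j^2=(t,t)_Y$, so $L$ preserves the pairings.

For $\beta\neq0$, insertions of $1$ give zero on both sides. Inserting $\phi\in\fh_d$ on $Y$, or $L\phi$ on $\cX$, amounts to differentiating in $t$. This commutes with the locally uniform limit in Theorem~\ref{thm:main}.

For $\beta=0$, the invariants with no insertion from $\fh_d$ or its image agree. The others vanish for reasons of support or dimension unless they contain a unit insertion, and then they reduce to the pairings.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:A}]
Take $n=1$, let $Y$ be the resolution of $\cX_0$ at $p$, and let the full torus act. The equation $t=\theta$ is the substitution in the statement. The map $L$ is an isometry of the localized equivariant cohomologies. It therefore identifies the orthogonal complements of the outer classes, which are the cohomologies of the two local surfaces.

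Choose equivariant outer lifts of the insertions $\chi_v$ from the proof of Proposition~\ref{pro:rec}. For $\phi,\phi'\in\fh_m$, the Topological Recursion Relations give, on either surface,
\[
\dbl{\psi\chi_v,\phi,\phi'}_{0,k_v}=\sum_{\nu+\nu'=k_v}\sum_i\dbl{\chi_v,\phi_i}_{0,\nu}\dbl{\phi^i,\phi,\phi'}_{0,\nu'}.
\]
The terms with $\nu=0$ vanish, because $\chi_v$ is outer. Those with $\nu'=0$ sum to $\dbl{\chi_v,\phi\star\phi'}_{0,k_v}$, where $\star$ is the quantum product of the local surface. All other terms agree on the two surfaces, by Theorem~\ref{thm:main}(3), differentiation in $t$, and the String Equation. The component of $\phi\star\phi'$ along the local unit is fixed by the pairing. So its components along $\fh_m$ satisfy the same linear equations on both surfaces, with entire coefficients.

At $u=0$ and in the non-equivariant limit, the matrix of these equations is $\langle\chi_v,1_{v'}\rangle_{0,k_v}$. We saw after \eqref{eq:diag} that this is zero if $k_{v'}>k_v$, and that if $k_{v'}=k_v$ it is non-zero exactly when $v'=v$. The matrix is thus invertible, and the two products are expansions of the same meromorphic function.
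\end{proof}

\begin{rem*}
The subspace $H^-$ plays the role of the opposite subspace at the orbifold point, in the sense of \cite{CIT}. It is not preserved by monodromy, and the spiral serves to move it into a position adapted to the degeneration of $C_\theta$. We make no claim about limits along straight segments when $n>1$.
\end{rem*}

\begin{rem*}
Theorem~\ref{thm:main} does not cover degree-zero invariants of positive genus, or descendants of $1$ and of classes in $H^2(M)$. The only quotient surface singularities with a $\QQ$-Gorenstein smoothing which we have not treated are the rational double points of types $D$ and $E$ \cite{KSB}. For these the question is the usual Crepant Resolution Conjecture.
\end{rem*}

\end{document}
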